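# Entropy and volume growth for Sobolev and piecewise smooth maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yomdin's bound on volume growth and Buzzi's bound on tail entropy are extended to maps whose smoothness is measured in $L_p$. For a self-map of a closed $d$-dimensional manifold with Sobolev or Besov smoothness $s>1+d/p$, both bounds hold as if the map had $r=s-(d-1)/p$ continuous derivatives. The Sobolev embedding provides only $s-d/p$. The exponent $r$ is optimal for $l$-dimensional volumes when $r\ge l$, and for tail entropy when $r\ge d$. The same method proves Shub's entropy conjecture, and the existence of measures of maximal entropy, for every $C^1$ map that is piecewise $C^\infty$, with no condition on the shape of the pieces. These two conclusions also hold for a Besov class containing maps that are nowhere $C^2$. The proofs combine adaptive approximation along an orbit with polynomial partitioning.

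## 1. Introduction

Several basic properties of entropy depend on how much complexity a map can create at small scales. This complexity is measured in two ways, by the *tail entropy* and by the excess of *volume growth* over topological entropy. Both are classically bounded in terms of the number of continuous derivatives of the map. We show here that they are controlled by the rate at which the map can be approximated on boxes adapted to its singularities. This rate can be much higher.

Throughout, $M$ is a closed Riemannian manifold of dimension $d$, the map $f:M\to M$ is $C^1$, and
$$R(f):=\lim_{n\to\infty}\frac1n\log^+\max_M\|Df^n\|.$$
The Bowen ball $B_n(z,\varepsilon)$ consists of the points $x$ with $\operatorname{dist}(f^jx,f^jz)\le\varepsilon$ for $0\le j\le n$. The tail entropy and the $l$-dimensional volume growth are
$$h^*(f):=\lim_{\varepsilon\to0}\sup_z h_{\rm top}\big(f,B_\infty(z,\varepsilon)\big),\qquad v_l(f):=\sup_\sigma\limsup_{n\to\infty}\frac1n\log\operatorname{vol}_l(f^n\circ\sigma).$$
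Here $\sigma$ runs over the $C^\infty$ maps $[0,1]^l\to M$, and volume is counted with multiplicity.

If $f$ is $C^r$, the theorems of Yomdin [22] (see also [9]) and Buzzi [5] give
$$v_l(f)\le h_{\rm top}(f)+\frac lr R(f),\qquad h^*(f)\le\frac dr R(f).\tag{1.1}$$
When (1.1) holds for all $r$, two consequences follow. First, integrating closed forms over cycles shows that the spectral radius of $f$ on real homology satisfies
$$\log\operatorname{sp}(f_*)\le h_{\rm top}(f),\tag{1.2}$$
as conjectured by Shub [19]. Second, $h^*(f)=0$. The function $\mu\mapsto h_\mu(f)$ is then upper semicontinuous [14], so a measure of maximal entropy exists. For $C^\infty$ maps the latter facts are due to Newhouse [16].

Neither consequence holds for all $C^1$ maps. Measures of maximal entropy can fail to exist in every finite smoothness [13]. Continuous piecewise affine counterexamples to (1.2) are classical (see the introduction of [11]), and a $C^1$ counterexample was recently given in [17]. Positive results in finite smoothness have relied on assumptions about the manifold or the dynamics, such as being away from homoclinic tangencies [11].

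Building on work of Luo and Yang [12], Tang and Li [20] recently replaced $dR(f)$ in the tail entropy bound by the growth rate of the exterior powers of $Df^n$. Their denominator is still the Hölder exponent. For a map in $W^{s,p}$, all these bounds therefore apply with $s-d/p$ in the denominator. For a $C^1$ spline they generally apply only with $r\le2$, and give neither of the two consequences.

This leaves two questions, for which we have found no answer in the literature. What is the correct exponent in (1.1) for Sobolev maps? Does the entropy conjecture hold for piecewise smooth $C^1$ maps?

Theorems 5.1 and 6.1 address the first. If $f$ belongs to the Besov class $B^s_{p,\infty}$, with $0<p<\infty$ and $s>1+d/p$, then (1.1) holds with
$$r=s-\frac{d-1}{p}.\tag{1.3}$$
The first inequality is optimal when $r\ge l$, and the second when $r\ge d$. The number (1.3) is the smoothness of the traces of $f$ on lines. One might expect $l$-dimensional volumes to be governed by the smoother traces on $l$-planes, but our examples show otherwise. The gain $1/p$ over the embedding is unbounded as $p\to0$, which yields (1.2) for a class containing nowhere $C^2$ maps.

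Theorem 5.3 answers the second question. If $f$ is $C^1$ and, locally, agrees at each point with one of finitely many $C^\infty$ maps, then (1.1) holds for every $r$.

We do not decide (1.2) for general $C^{1+a}$ maps, a problem singled out in [24]. The cases of (1.3) where optimality remains open are listed in Remark 6.3.

The advantage of adaptive partitions for Sobolev functions goes back to Birman and Solomyak [1]; see the survey [8]. It has been used to bound persistence barcodes [3]. Yomdin [23] showed that approximation rates can replace regularity in Sard's theorem. The additional difficulty in dynamics is that, after $n$ iterations, a disc has met singularities at $n$ different times, and all of them must be resolved more finely at the next step. We do this simultaneously, at a cost independent of $n$.

The geometric tool for this purpose is developed in Section 2. Section 3 formulates an approximation condition, and Section 4 proves that it implies (1.1). In Section 5 the condition is verified for the two classes of maps. Section 6 contains the examples.

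## 2. Reparametrizations adapted to a family of measures

Let $\mathbb I:=[0,1]^l$ and fix an integer $q\ge2$. Vectors carry the maximum norm. For a map $y$ on $\mathbb I$ we write
$$\|y\|_i:=\max_{|\beta|\le i}\sup|\partial^\beta y|,\qquad [y]_i:=\max_{1\le|\beta|\le i}\sup|\partial^\beta y|.$$
A *reparametrization* is a $C^q$ map $\chi:\mathbb I\to\mathbb I$. By the chain rule, $[y\circ\chi]_i\le C[y]_i$ for $i\le q$, where $C$ depends only on $l$, $q$ and a bound for $[\chi]_q$.

*Subdividing with mesh* $\tau\le1$ means cutting $\mathbb I$ into $\lceil1/\tau\rceil^l$ equal cubes and composing with their affine parametrizations $\chi$. Then $[y\circ\chi]_q\le\tau[y]_q$. By Taylor's formula, there is a polynomial $P$ of degree less than $q$ with
$$\|y\circ\chi-P\|_q\le C\tau^q[y]_q.\tag{2.1}$$

A semialgebraic set has *complexity* at most $B$ if it is a Boolean combination of at most $B$ polynomial inequalities of degree at most $B$. Its closure and its connected components have complexity bounded in terms of $B$ and the dimension [2]. We use three known results.

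**(F1)** *The algebraic lemma* [9, 4, 18]. A compact semialgebraic subset of $[0,1]^N$ of dimension at most $l$ and complexity at most $B$ is the union of the images of at most $C(N,B,q)$ maps $\psi\in C^q(\mathbb I,\mathbb R^N)$ with $[\psi]_q\le1$.

**(F2)** *Decomposition* [6]. Given $n\ge2$ polynomials of degree at most $D$, one can partition $\mathbb R^l$ into at most $Cn^C$ semialgebraic sets of complexity at most $C$, on each of which all the polynomials have constant sign. Here $C=C(l,D)$.

**(F3)** *Polynomial partitioning* [10, Theorem 0.3]. Let $\Gamma$ be a finite set of algebraic hypersurfaces in $\mathbb R^l$ of degree less than $q$, and let $D\ge1$. There is a nonzero polynomial $\Pi$ of degree at most $D$ such that every component of $\{\Pi\ne0\}$ meets at most $C(l,q)\,\#\Gamma/D$ members of $\Gamma$. By the Milnor–Thom bound there are at most $c_0D^l$ components, with $c_0=c_0(l)$.

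We first put (F1) in a form that treats all polynomials of a given degree at once. A basis of maximal determinant serves a similar purpose in [20].

**Lemma 2.1.** *Let $X\subset\mathbb I$ be defined by $n\ge2$ polynomials of degree at most $D$. Then $\overline X$ is the union of the images of at most $Cn^C$ reparametrizations $\chi$ such that*
$$[P\circ\chi]_q\le C\operatorname{osc}_XP$$
*for every polynomial $P$ of degree less than $q$. In particular $[\chi]_q\le C$. The constant depends only on $l,q,D$.*

*Proof.* By (F2) it suffices to treat a compact set $Y$ of bounded complexity. Consider the restrictions to $Y$ of the polynomials of degree less than $q$, modulo constants, with the norm $\operatorname{osc}_Y$. Take an Auerbach basis $P_1,\dots,P_N$ of this space, and add constants so that $P_i(Y)\subset[0,1]$. On $Y$, every $P$ equals a constant plus $\sum c_iP_i$ with $|c_i|\le\operatorname{osc}_YP$.

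Apply (F1) to $\{(t,P_1(t),\dots,P_N(t)):t\in Y\}$, and let $\chi$ consist of the first $l$ components of $\psi$. Then $[P_i\circ\chi]_q\le1$ for all $i$, and the claim follows. ∎

The next result is a version of the cuttings of computational geometry [7] in which the cells are smooth images of a cube.

**Proposition 2.2.** *Let $(P_i)$ be a finite family of polynomials of degree less than $q$. Let $(\nu_i)$ be nonatomic measures on $\mathbb R$ with $\sum_i\nu_i(\mathbb R)\le W$, where $0<W<\infty$. For $K\ge1$ and $\gamma>0$, the cube $\mathbb I$ is covered by the images of at most $CK^{l+\gamma}$ reparametrizations $\chi$ with $[\chi]_q\le C$, for each of which there are compact intervals $J_i$ such that*
$$P_i\circ\chi(\mathbb I)\subset J_i\subset P_i(\mathbb I),\qquad [P_i\circ\chi]_q\le C|J_i|,\qquad \sum_i\nu_i(J_i)\le \frac WK.$$
*The constant depends only on $l,q,\gamma$, and not on the number of polynomials.*

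*Proof.* We claim that for every $D\ge1$ there is a nonzero $\Pi$ of degree at most $D$ such that each component $O$ of $\{\Pi\ne0\}$ satisfies
$$\sum_i\nu_i(P_i(O))\le c_1W/D,\qquad c_1=c_1(l,q).\tag{2.2}$$
We may assume that $\nu_i$ is carried by $P_i(\mathbb R^l)$. Fix $\omega>0$. For each $i$, cut the line into intervals of $\nu_i$-mass $\omega$ and at most one interval of smaller mass. In each interval of mass $\omega$, choose a value $a\in P_i(\mathbb R^l)$. There are infinitely many choices, so we can make all the hypersurfaces $\{P_i=a\}$ distinct. Their number is at most $W/\omega$.

An interval containing $n$ of the values chosen for $i$ has $\nu_i$-mass at most $(n+3)\omega$. Since $P_i(O)$ is an interval, (F3) bounds the sum in (2.2) by $CW/D$ plus $3\omega$ times the number of polynomials. Taking $\omega$ small proves the claim.

Fix an integer $D\ge2c_1$ with $c_0D^l\le(D/c_1)^{l+\gamma/2}$. For each component $O$, apply the claim again to the restrictions of $\nu_i$ to $P_i(O)$. Continue for $u$ generations, where $u\ge1$ is minimal with $(D/c_1)^u\ge K$. We obtain at most $CK^{l+\gamma/2}$ sets
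$$X=O_1\cap\dots\cap O_u\cap\mathbb I.$$
Their union omits only finitely many hypersurfaces, so their closures cover $\mathbb I$.

Let $J_i$ be the closed convex hull of $P_i(X)$. Apart from its endpoints, it lies in $P_i(O_1)\cap\dots\cap P_i(O_u)$. Hence $\sum_i\nu_i(J_i)\le W/K$. Each $X$ is defined by at most $Cu$ polynomials of bounded degree. Lemma 2.1 therefore covers $\overline X$ with at most $Cu^C\le C'K^{\gamma/2}$ reparametrizations of the required kind. ∎

## 3. An approximation condition

We shall measure intervals in a way that gives more weight to the places where a map is singular. A *gauge of order $r$* is a Borel measure $\nu$ on $\mathbb R$ for which there are constants $C$, $b>0$ and $\theta>1/r$ with
$$\nu(I)\le C|I|^\theta,\qquad \nu(J)\le C\Big(\frac{|J|}{|I|}\Big)^b\nu(I)\tag{3.1}$$
for all intervals $J\subset I$ of length at most one.

**Lemma 3.1.** *Let $0<b\le1$. The second inequality in (3.1) holds, with $C=C(b)$, for Lebesgue measure, for the measures $|u-v|^{b-1}du$ with $v\in\mathbb R$, and for their positive superpositions.*

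*Proof.* The integral of $|u-v|^{b-1}$ over $I$ is comparable to $|I|(|I|+\operatorname{dist}(v,I))^{b-1}$. Moreover,
$$|J|+\operatorname{dist}(v,J)\ge\frac{|J|}{|I|}\big(|I|+\operatorname{dist}(v,I)\big).$$
This gives the inequality for each $v$. The other cases are immediate. ∎

Let $\Omega\subset\mathbb R^d$ be an open cube. Let $H:\Omega\to\mathbb R^N$ have bounded derivatives of all orders, with $H_k(x)=x_k$ for $k\le d$. For a box $Q=I_1\times\dots\times I_N$, put
$$\lambda(Q):=\sum_k\nu(I_k).$$
Let $S_i(Q)$ be the set of $C^i$ maps $y:\mathbb I\to\Omega$ such that
$$H\circ y(\mathbb I)\subset Q,\qquad [H_k\circ y]_i\le|I_k|\quad(1\le k\le N).$$
A *patch* of $Q$ is the image of a map in $S_1(Q)$. For Besov maps $H$ will be the identity. For piecewise smooth maps, the additional components will locate the interfaces.

**Definition 3.2.** Let $F:\Omega\to\mathbb R^d$ have a uniformly continuous derivative. We call $F$ *$r$-approximable* if there are a map $H$ as above and a gauge $\nu$ of order $r$ with the following property. For all $l\ge1$ and $q\ge2$, one can assign a smooth map $T=T_{Q,E}:\Omega\to\mathbb R^d$ to each small box $Q$ and each patch $E$ of $Q$, so that:

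- **(A1)** $\|(F-T)\circ x\|_1\le\eta\,\lambda(Q)^r$ for all $x\in S_1(Q)$ with values in $E$.
- **(A2)** $\|DT\circ y-DF(a)\|_i\le\eta$ for $i\in\{1,q\}$, $y\in S_i(Q)$ and $a\in E$.
- **(A3)** If $Q'\subset Q$, if $E'\subset E$ is a patch of $Q'$, and if $y\in S_q(Q')$, then
$$\|(T-T_{Q',E'})\circ y\|_q\le\eta\big(\lambda(Q)^r+\operatorname{dist}(y(0),E')\big).$$

Here $\eta$ tends to zero with the diameter of $Q$, uniformly in the boxes, patches and maps.

A $C^1$ map $f:M\to M$ is *$r$-approximable* if, in some finite smooth atlas, each local representative of $f$ is $r$-approximable on a cube around each point of its domain.

Thus (A1) prescribes the rate of approximation, (A2) says that the approximants are nearly affine, and (A3) says that they change little under refinement.

## 4. A general bound for volume growth and tail entropy

**Theorem 4.1.** *Let $f$ be $r$-approximable, let $l\ge1$, and let $a>lR(f)/r$. There is an $\varepsilon_0>0$ with the following property. For every $C^\infty$ map $\sigma:\mathbb I\to M$ and all $z\in M$, $n\ge0$, the set $\sigma^{-1}B_n(z,\varepsilon_0)$ is covered by the images of at most $C_\sigma e^{an}$ maps $\varphi\in C^1(\mathbb I,\mathbb I)$ satisfying*
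$$\|D(f^j\circ\sigma\circ\varphi)\|\le1,\qquad0\le j\le n.$$
*Here $C_\sigma$ is independent of $z$ and $n$. Consequently, (1.1) holds.*

The proof follows the true images of a disc by smooth approximate images, whose accuracy increases geometrically into the past.

### The local setting

Choose compact subsets of the coordinate domains that cover $M$. At $f^jz$, use a chart whose compact set contains this point, translated so that the point becomes the origin. Then $f$ is represented by maps $F_j$ with $F_j(0)=0$.

By compactness, the maps $F_j$, $H_j$ and the gauges $\nu_j$ can be taken, up to translation of the domain, from a finite list independent of $z$. Their domains contain a fixed cube around $0$. We may use the same $C,\theta,b$ in (3.1) for all $j$. We write $\lambda_j$ for the function $\lambda$ associated with $\nu_j$.

Put $A_j:=DF_j(0)$ and fix $\Lambda>L>e^{R(f)}$. Then
$$\|A_{j-1}\cdots A_{j'}\|\le CL^{j-j'}\qquad(j'<j).\tag{4.1}$$
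Fix $q\ge2$, $\gamma>0$ and an integer $m$ such that $\kappa:=\Lambda^{-m}\le1/2$. The scale $\varepsilon$ is chosen last.

Constants $C,c$ are independent of $m,\varepsilon,n$ and $z$. The notation $o(\cdot)$ refers to $\varepsilon\to0$ with $m$ fixed. It is uniform in $n,j,z$ and in all the discs and boxes considered.

Call a $C^q$ map $y$ *$\delta$-interior* to a box $Q=\prod I_k$ at time $j$ if, for all $k$,
$$H_{j,k}\circ y(\mathbb I)+[-\delta,\delta]\subset I_k,\qquad [H_{j,k}\circ y]_q\le|I_k|/2.$$
Let $Q_j^0$ be the cube with center $H_j(0)$ and side $C_1\varepsilon$. We choose $C_1$ so that every $y$ with $\|y\|_q\le4\varepsilon$ is $\varepsilon$-interior to it.

If $y$ is $\delta$-interior to $Q\subset Q_j^0$, then $\|y\|_q\le C\varepsilon$ and $|I_k|\ge2\delta$. Since $H_j$ is smooth, for $i\in\{1,q\}$ we have
$$\|w-y\|_i\le c\delta\quad\Longrightarrow\quad\|H_j\circ w-H_j\circ y\|_i\le\delta/2\ \text{ and }\ w\in S_i(Q).\tag{4.2}$$

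**Lemma 4.2.** *Let $i\in\{1,q\}$, and let $\delta_j\le\varepsilon$ be a finite sequence with $\delta_{j+1}=\Lambda\delta_j$. Suppose that $u_j$ is $\delta_j$-interior to $Q_j\subset Q_j^0$, and that $T_j$ is the approximant of $F_j$ assigned to $Q_j$ and one of its patches. Let $w_0=u_0$. Suppose that, whenever $w_j\in S_i(Q_j)$, the map $w_{j+1}$ is defined and*
$$w_{j+1}-u_{j+1}=T_j\circ w_j-T_j\circ u_j+g_j,\qquad\|g_j\|_i=o(\delta_j).$$
*Then, for small $\varepsilon$, we have $w_j\in S_i(Q_j)$ and $\|w_j-u_j\|_i=o(\delta_j)$ for all $j$.*

*Proof.* Put $e_j:=w_j-u_j$, and assume that $\|e_{j'}\|_i\le c\delta_{j'}$ for $j'\le j$. By (4.2), $u_j+te_j\in S_i(Q_j)$ for $0\le t\le1$. We have
$$e_{j+1}=A_je_j+\int_0^1\big(DT_j\circ(u_j+te_j)-A_j\big)e_j\,dt+g_j.$$
By (A2) and the continuity of $DF_j$, the last two terms have $C^i$ norm $o(\delta_j)$. The same holds at earlier times. Hence (4.1) gives
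$$\|e_{j+1}\|_i\le o(1)\sum_{j'\le j}L^{j-j'}\delta_{j'}=o(\delta_{j+1}),$$
because $L<\Lambda$. The factor $o(1)$ does not depend on $j$, so the induction closes. ∎

### Cells and their refinement

Let $\sigma:\mathbb I\to\mathbb R^d$ satisfy $\|\sigma\|_q\le2\varepsilon$, and put
$$\Sigma_n:=\{t\in\mathbb I:\ |F_{j-1}\circ\dots\circ F_0\circ\sigma(t)|\le\varepsilon\text{ for }0\le j\le n\}.$$

An *$n$-cell* consists of a reparametrization $\varphi$, boxes $Q_j\subset Q_j^0$ for $j\le n$, and patches $E_j$ of $Q_j$ for $j<n$, subject to three conditions. To state them, let $T_j:=T_{Q_j,E_j}$ and define
$$x_0=y_0:=\sigma\circ\varphi,\qquad x_{j+1}:=F_j\circ x_j,\qquad y_{j+1}:=T_j\circ y_j,\qquad\delta_j:=\varepsilon\Lambda^{j-n-m}.$$
The conditions are:

- **(C1)** $y_j$ is $\delta_j$-interior to $Q_j$ for $j\le n$.
- **(C2)** $x_j$ takes its values in $E_j$ for $j<n$.
- **(C3)** $\sum_{j\le n}\delta_j^{-1/r}\lambda_j(Q_j)\le1$.

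By (C3), $\lambda_j(Q_j)^r\le\delta_j$. Thus (A1) and Lemma 4.2, with $g_j=(F_j-T_j)\circ x_j$, give
$$\|x_j-y_j\|_1=o(\delta_j),\qquad\|x_j\|_1\le C\varepsilon\qquad(j\le n).\tag{4.3}$$
Since $\theta>1/r$, we also have
$$(\kappa\varepsilon)^{-1/r}\lambda_j(Q_j^0)=o(1).\tag{4.4}$$
In particular, $\varphi=\mathrm{id}$ and $Q_0=Q_0^0$ form a $0$-cell.

**Lemma 4.3.** *For all sufficiently small $\varepsilon$, independently of $n$ and $z$, the following holds. If $\varphi$ belongs to an $n$-cell, then $\varphi(\mathbb I)\cap\Sigma_{n+m}$ is covered by the images of at most $Cm^C\kappa^{-e}$ reparametrizations belonging to $(n+m)$-cells, where*
$$e:=\frac{l+\gamma}r+\frac lq+\frac l{rbq}.$$

*Proof.* We keep the notation $\delta_j=\varepsilon\Lambda^{j-n-m}$ for all $j\le n+m$. The accuracies required of the new cells are then $\kappa\delta_j$. Put
$$u_j:=y_j\quad(j\le n),\qquad u_{j+1}:=A_ju_j\quad(n\le j<n+m).$$
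Since $m$ is fixed and the $F_j$ are $C^1$, the maps $x_j$ are defined up to time $n+m$ when $\varepsilon$ is small. From (4.3) we get
$$\|x_j-u_j\|_1=o(\delta_j)\qquad(j\le n+m).\tag{4.5}$$
We now reparametrize a bounded number of times, keeping the names $\varphi,x_j,u_j$ for the composed maps. All the reparametrizations have bounded derivatives, so (4.5) remains true.

*Step 1: restriction to the Bowen ball.* Subdivide with mesh $c\kappa^{1/q}$. By (2.1), (4.1) and $L^m\le1/\kappa$, there are polynomial maps $P_j$ of degree less than $q$ with
$$\|u_j-P_j\|_q\le\varepsilon\qquad(n<j\le n+m).$$
If $\varphi(t)\in\Sigma_{n+m}$, then (4.5) places $t$ in
$$X:=\{t\in\mathbb I:\ |P_j(t)|\le3\varepsilon\text{ for }n<j\le n+m\}.$$
Lemma 2.1 covers $X$ with $Cm^C$ reparametrizations. After composing with one of them, $\|u_j\|_0\le4\varepsilon$ and $[u_j]_q\le C\varepsilon$ for $j>n$. For $j\le n$, the derivative bounds in (C1) have grown by at most a constant factor.

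Put $Q_j:=Q_j^0$ for $j>n$. After a subdivision with constant mesh, $u_j$ is $\delta_j$-interior to $Q_j=\prod_kI_{j,k}$ for every $j\le n+m$. By (C3) and (4.4),
$$\sum_{j\le n+m}\delta_j^{-1/r}\lambda_j(Q_j)\le2.\tag{4.6}$$

*Step 2: simultaneous refinement of the boxes.* Let $\zeta:=c_2\kappa^{1/(rb)}$, where $c_2\le1/2$ is a small constant. Subdivide with mesh $c\zeta^{1/q}$. By (2.1) there are polynomials $P_{j,k}$ of degree less than $q$ with
$$\|H_{j,k}\circ u_j-P_{j,k}\|_q\le\zeta|I_{j,k}|.\tag{4.7}$$
Apply Proposition 2.2 to these polynomials, with the measures $\delta_j^{-1/r}\nu_j|_{I_{j,k}}$ and with $W=2$, $K=8\kappa^{-1/r}$. For each resulting $\chi$ we obtain intervals $J_{j,k}$ such that
$$\sum_{j,k}\delta_j^{-1/r}\nu_j(J_{j,k}\cap I_{j,k})\le\kappa^{1/r}/4.$$
Let $I'_{j,k}$ be the set of points of $I_{j,k}$ within distance $2\zeta|I_{j,k}|+\delta_j$ of $J_{j,k}$. Put $Q_j':=\prod_kI'_{j,k}$.

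We drop the indices for a moment. By (4.7), $I'$ contains the $\delta$-neighborhood of the range of $H\circ u\circ\chi$. It also contains every point of $I$ within $\zeta|I|$ of that range, so $|I'|\ge\zeta|I|$. Since $J\subset P(\mathbb I)$ lies within $\zeta|I|$ of $I$,
$$|J|\le|J\cap I|+2\zeta|I|\le3|I'|.$$
Therefore
$$[H\circ u\circ\chi]_q\le C|J|+C\zeta|I|\le C|I'|.$$
Compose with $\chi$ and subdivide with constant mesh. We then have, for all $j,k$,
$$u_j\text{ is }\delta_j\text{-interior to }Q_j',\qquad[H_{j,k}\circ u_j]_q\le|I'_{j,k}|/4.\tag{4.8}$$

The set $I'\setminus J$ is covered by two subintervals of $I$ of length at most $2\zeta|I|$ and two of length at most $\delta$. Both inequalities in (3.1), together with (4.6), now give
$$\sum_j\delta_j^{-1/r}\lambda_j(Q_j')\le\frac{\kappa^{1/r}}4+C\zeta^b+C\sum_j\delta_j^{\theta-1/r}\le\kappa^{1/r}.\tag{4.9}$$
For the last inequality we choose $c_2$ small, and use that the geometric sum is at most $C\varepsilon^{\theta-1/r}$. This is (C3) for the accuracies $\kappa\delta_j$.

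*Step 3: correction of the approximate orbit.* By (4.2), (4.5) and (4.8), $x_j\in S_1(Q_j')$. Its image $E_j'$ is therefore a patch of $Q_j'$, and (C2) holds. For $j<n$ we have $Q'_j\subset Q_j$ and $E_j'\subset E_j$. Put
$$T_j':=T_{Q_j',E_j'},\qquad g_j:=T_j'\circ u_j-u_{j+1}.$$
We claim that $\|g_j\|_q=o(\delta_j)$.

For $j<n$, we have $g_j=(T_j'-T_j)\circ u_j$. The claim follows from (A3), (4.5) and $\lambda_j(Q_j)^r\le\delta_j$.

For $j\ge n$, we have $g_j=(T_j'-A_j)\circ u_j$ and $\delta_j\ge\kappa\varepsilon$. Condition (A2) and $[u_j]_q\le C\varepsilon$ give $[g_j]_q=o(\varepsilon)$. For the values of $g_j$, observe that
$$T_j'\circ u_j=T_j'\circ x_j+o(\varepsilon)=F_j\circ x_j+o(\varepsilon)=A_ju_j+o(\varepsilon)$$
uniformly on $\mathbb I$. The first equality uses (A2) on the segment from $u_j$ to $x_j$. The second uses (A1) and (4.9), and the third uses (4.5). This proves the claim.

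Define $y_0':=u_0$ and $y_{j+1}':=T_j'\circ y_j'$. Lemma 4.2, with $i=q$, gives $\|y_j'-u_j\|_q=o(\delta_j)$. By (4.2), (4.8) and $|I'_{j,k}|\ge2\delta_j$, the map $y_j'$ is $\delta_j/2$-interior to $Q_j'$. Since $\kappa\le1/2$, this proves (C1).

Step 1 multiplies the number of maps by at most $Cm^C\kappa^{-l/q}$, and Step 2 by at most $C\zeta^{-l/q}K^{l+\gamma}$. Their product is the stated bound. ∎

*Proof of Theorem 4.1.* Choose $\Lambda$ close to $e^{R(f)}$, $\gamma$ small and $q$ large, so that the exponent $e$ of Lemma 4.3 satisfies $e\log\Lambda<a$. Choose $m$ so large that $Cm^C\kappa^{-e}\le\exp(am)$. Then choose $\varepsilon$ as in that lemma, and put $\varepsilon_0:=c\varepsilon$ with $c$ small.

A smooth disc in $M$ can be cut into finitely many pieces, independently of $z$, so that those meeting $B_0(z,\varepsilon_0)$ satisfy $\|\sigma\|_q\le2\varepsilon$ in the chart at $z$. For such a piece, $\sigma^{-1}B_n(z,\varepsilon_0)\subset\Sigma_n$. Apply Lemma 4.3 $\lfloor n/m\rfloor$ times. By (4.3), the derivatives of $f^j\circ\sigma\circ\varphi$ are uniformly bounded for $j\le m\lfloor n/m\rfloor$, and hence for $j\le n$. A last subdivision makes the bound equal to one.

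It remains to deduce (1.1). The manifold is covered by $\exp(nh_{\rm top}(f)+o(n))$ balls $B_n(z,\varepsilon_0)$, where now $n\to\infty$. Each $f^n\circ\sigma\circ\varphi$ has bounded volume. The area formula therefore gives $v_l(f)\le h_{\rm top}(f)+a$.

For the tail entropy, take $l=d$ and cover $M$ by finitely many smooth discs. For any $\varepsilon'>0$, the image of each $\sigma\circ\varphi$ is covered by $C(\varepsilon')$ balls $B_n(\cdot,\varepsilon')$. Hence $h_{\rm top}(f,B_\infty(z,\varepsilon_0))\le a$ for all $z$. Letting $a$ decrease to $lR(f)/r$ finishes the proof. ∎

## 5. Two classes of maps

### Class I: Sobolev and Besov maps

A function $F\in L_p(\mathbb R^d)$ belongs to $B^s_{p,\infty}$ if its finite differences of some integer order $n>s$ satisfy $\|\Delta_v^nF\|_{L_p}\le C|v|^s$. This space contains $W^{s,p}$ when $p\ge1$. A map $f:M\to M$ is of class $B^s_{p,\infty}$ if its representatives in some finite smooth atlas belong locally to this space. When $s>1+d/p$, such a map is $C^1$.

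**Theorem 5.1.** *Let $0<p<\infty$ and $s>1+d/p$. If $f$ is of class $B^s_{p,\infty}$, then for $1\le l\le d$,*
$$v_l(f)\le h_{\rm top}(f)+\frac{lR(f)}{s-(d-1)/p},\qquad h^*(f)\le\frac{dR(f)}{s-(d-1)/p}.$$

*Proof.* Put $\alpha:=s-d/p>1$ and $r_0:=\alpha+1/p$. By Theorem 4.1, it suffices to show that a compactly supported $F\in B^s_{p,\infty}$ is $r$-approximable whenever $r_0/\alpha<r<r_0$. We take $H$ to be the identity.

*Step 1: local errors.* Let $D:=\lfloor s\rfloor$. For $j\ge0$ and $k\in\mathbb Z^d$, put $G_{j,k}:=2^{-j}(k+[0,2]^d)$ and
$$e_{j,k}:=\min_{\deg T\le D}\Big(\sup_{G_{j,k}}|F-T|+2^{-j}\sup_{G_{j,k}}|\nabla(F-T)|\Big).$$
We claim that
$$\sum_ke_{j,k}^p\le C2^{-j\alpha p}.\tag{5.1}$$
Expand $F$ in sufficiently smooth, compactly supported wavelets, normalized in $L_\infty$. The coefficients of level $i\ge0$ have $\ell_p$ quasi-norm at most $C2^{-i\alpha}$ [21, Chapter 1]. Let $c_i(k)$ be the largest modulus of a coefficient of level $i$ whose wavelet meets $G_{j,k}$. Counting overlaps gives
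$$\|c_i\|_{\ell_p}\le C2^{(j-i)_+d/p}\,2^{-i\alpha}.$$
Take for $T$ a Taylor polynomial of the sum of the levels $i<j$. Then
$$e_{j,k}\le C\sum_{i<j}2^{-(j-i)(D+1)}c_i(k)+C\sum_{i\ge j}2^{i-j}c_i(k).$$
The terms of the two sums have $\ell_p$ quasi-norms at most $C2^{-j\alpha}$ times $2^{-(j-i)(D+1-s)}$ and $2^{-(i-j)(\alpha-1)}$, respectively. Both decay geometrically, which proves (5.1).

*Step 2: a measure that controls the errors.* Choose $r_1$ with $\max\{r,\alpha,1/p\}<r_1<r_0$. Put $\theta:=\alpha/r_1$, so that $1/r<\theta<1$. For $a\in\mathbb Z$, let $e_j(a)$ be the maximum of $e_{j,k}$ over those $k$ with a coordinate equal to $a$. Define
$$\mu:=\sum_{j\ge0}\sum_ae_j(a)^{1/r_1}\,U_{j,a},$$
where $U_{j,a}$ is the uniform probability measure on $2^{-j}[a,a+2]$.

By (5.1) and Hölder's inequality, the sum of $e_j(a)^{1/r_1}$ over any $n$ values of $a$ is at most $Cn^{1-1/(pr_1)}2^{-j\theta}$. Let $|I|\le1$. The contribution of level $j$ to $\mu(I)$ is thus at most
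$$C|I|^\theta(2^j|I|)^{1-\theta}\quad\text{if }2^j|I|\le1,\qquad C|I|^\theta(2^j|I|)^{1-r_0/r_1}\quad\text{otherwise}.$$
Summing gives $\mu(I)\le C|I|^\theta$. In particular, the compactly supported measure $\mu$ is finite.

Let $Q$ be a box whose longest side $I$ has length $\rho\in(2^{-j-1},2^{-j}]$. Choose $G_{j,k}\supset Q$, and let $T_Q$ attain $e_{j,k}$. The interval $I$ occupies at least a quarter of the corresponding side of $G_{j,k}$. Hence
$$e_{j,k}\le(4\mu(I))^{r_1},\qquad e_{j,k}\le C\rho^\alpha.\tag{5.2}$$

*Step 3: the gauge.* Choose $b\in(0,1)$ so small that $r_2:=r_1/(1+b/\theta)>r$. Let $\nu$ have density $u\mapsto\int|u-v|^{b-1}d\mu(v)$. For $|I|\le1$,
$$\nu(I)\le\int_{-1}^1|t|^{b-1}\mu(I-t)\,dt+|I|\,\mu(\mathbb R)\le C|I|^\theta.$$
By Lemma 3.1, $\nu$ is therefore a gauge of order $r$. Moreover, $\nu(I)\ge|I|^b\mu(I)\ge c\,\mu(I)^{1+b/\theta}$. So (5.2) gives
$$\sup_Q|F-T_Q|+\rho\sup_Q|\nabla(F-T_Q)|\le C\min\{\lambda(Q)^{r_2},\rho^\alpha\}.\tag{5.3}$$

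Put $T_{Q,E}:=T_Q$. Since $r_2>r$, condition (A1) follows from (5.3). Rescaling $Q$ to the unit cube shows that
$$\|P\circ y\|_i\le C\sup_Q|P|$$
for $y\in S_i(Q)$ and polynomials $P$ of degree at most $D$. Applied to $\nabla T_Q-\nabla F(a)$, this gives (A2), because $\alpha>1$. Applied on $Q'$ to $T_Q-T_{Q'}$, it gives (A3). ∎

Since $s-(d-1)/p>1+1/p$, we obtain the following.

**Corollary 5.2.** *Suppose that, for arbitrarily small $p>0$, the map $f$ is of class $B^s_{p,\infty}$ for some $s>1+d/p$. Then $h^*(f)=0$, the entropy conjecture (1.2) holds for $f$, and $f$ has a measure of maximal entropy.*

For an example, let $0<a<1$. Let $\psi$ be a function on the torus that equals $\|x\|_2^{1+a}$ near $0$ and is smooth elsewhere. Near the origin, its differences of order $n$ are $O(|v|^n(|x|+|v|)^{1+a-n})$. Hence $\psi\in B^{1+a+d/p}_{p,\infty}$ for every $p$. The corollary thus applies to
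$$f(x)=f_0(x)+\sum_{i\ge1}2^{-i}\psi(x-z_i)\,w,$$
where $f_0$ is smooth, $w\ne0$ is a vector, and the points $z_i$ are distinct and dense. By dominated convergence, the symmetric second difference of $f$ at $z_i$ is asymptotic to $2^{1-i}\|v\|_2^{1+a}w$. So $f$ is not $C^{1+a'}$ on any open set when $a'>a$.

### Class II: Piecewise smooth maps

We call $f$ *piecewise $C^\infty$* if every point has a neighborhood $U$ and finitely many $C^\infty$ maps $f_i:U\to M$ such that $f(x)\in\{f_i(x)\}$ for all $x\in U$. Nothing is assumed about the sets on which the different $f_i$ are used. Splines are examples, as are maps that are smooth on each closed simplex of a smooth triangulation.

**Theorem 5.3.** *If $f$ is $C^1$ and piecewise $C^\infty$, then $h^*(f)=0$ and $v_l(f)\le h_{\rm top}(f)$ for all $l$. In particular, the entropy conjecture (1.2) holds for $f$, and $f$ has a measure of maximal entropy.*

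*Proof.* We show that $f$ is $r$-approximable for every $r\ge2$. Near a given point $z$, we may discard the $f_i$ with $f_i(z)\ne f(z)$. On a small cube $\Omega$, a local representative $F$ is then a selection of finitely many maps $F_i$ with bounded derivatives of all orders. Put
$$Z_i:=\{x\in\Omega:\ F(x)=F_i(x),\ DF(x)=DF_i(x)\}.$$
The finitely many closed sets $\{F=F_i\}$ cover $\Omega$, so the union of their interiors is dense. Hence the closed sets $Z_i$ also cover $\Omega$.

Let $H$ consist of the coordinates and all entries of the matrices $DF_i-DF_k$. Put
$$\theta:=\frac1{r-1/2},\qquad d\nu:=(1+|u|^{\theta-1})\,du.$$
By Lemma 3.1, $\nu$ is a gauge of order $r$. Write $\lambda=\lambda(Q)$. Every side of $Q$ has length at most $\lambda$, and every side containing $0$ has length at most $C\lambda^{1/\theta}$.

Let $E$ be a patch of $Q$, and call $i$ *active* if $Z_i$ meets $E$. We claim that, for active $i,k$ and $n\in\{1,q\}$,
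$$[(F_i-F_k)\circ y]_n\le C\lambda^{r+1/2}\quad(y\in S_n(Q)),\qquad\sup_E|F_i-F_k|\le C\lambda^{r+1/2}.\tag{5.4}$$

Suppose first that $Z_i\cap Z_k$ meets $E$. The sides of $Q$ corresponding to $DF_i-DF_k$ then contain $0$, so
$$\|(DF_i-DF_k)\circ y\|_n\le C\lambda^{1/\theta}.$$
Since $[y]_n\le\lambda$, the Leibniz rule gives the first estimate in (5.4). Apply it to a map in $S_1(Q)$ with image $E$. As $F_i-F_k$ vanishes somewhere on $E$, the second estimate follows.

Since $E$ is connected, any two active indices are joined by a chain of such pairs, of bounded length. This proves (5.4). It also shows that $|DF_i-DF_k|\le C\lambda^{1/\theta}$ on $E$.

Set $T_{Q,E}:=F_i$ for any active $i$. At each point of $E$, the value and derivative of $F$ are those of some active $F_k$. Thus (5.4) gives (A1).

For (A2), take $a_0\in Z_i\cap E$. The norm of $DF_i\circ y-DF(a_0)$ is at most $C\operatorname{diam}Q$, and $DF$ is uniformly continuous.

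For (A3), an index $k$ that is active for $E'$ is also active for $E$, and $S_q(Q')\subset S_q(Q)$. So (5.4) bounds the derivatives of $(F_i-F_k)\circ y$. The mean value theorem bounds its value at $0$ by
$$C\lambda^{r+1/2}+C(\lambda^{1/\theta}+\operatorname{diam}Q)\operatorname{dist}(y(0),E').$$
This proves (A3). Theorem 4.1 now applies for every $r\ge2$. ∎

## 6. Optimality of the exponent

As in the classical examples [13, 22, 5], we insert small oscillations that are later amplified near a fixed point. To exploit the $L_p$ norm, we concentrate each oscillation near a coordinate axis. The coordinates then take turns: one is folded while all the others are close to zero.

**Theorem 6.1.** *Let $0<p<\infty$, $s>1+d/p$ and $r:=s-(d-1)/p$. For every $L\ge8$, there are self-maps of the $d$-torus of class $B^s_{p,\infty}$, with $R(f)=\log L$, as follows.*

*(i) If $r\ge d$, there is one with $h^*(f)=dR(f)/r$.*

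*(ii) If $1\le l\le\min\{d,r\}$, there is one with $v_l(f)\ge lR(f)/r$ and $h_{\rm top}(f)\le d\log3$.*

*Since $L$ is arbitrary, neither coefficient of $R(f)$ in Theorem 5.1 can be lowered in these ranges.*

*Proof.* We work on $(\mathbb R/8\mathbb Z)^d$. For integers $m\ge m_0$, with $m_0$ large, put
$$c_m:=2-\frac1m,\qquad w_m:=m^{-3},\qquad W_m:=[c_m-w_m,c_m+w_m].$$
The concentric intervals $\widehat W_m$ of twice the length are disjoint. In case (i), set $l:=d$, $m':=m$ and $t_m:=lm$. In case (ii), set $m':=m+l$ and $t_m:=m+(m+1)+\dots+(m+l-1)$.

*The construction.* Choose a smooth $8$-periodic function $g$ with values in $[-1,3]$ and $|g'|\le L$, such that:

- $g(x)=Lx$ on $[0,2/L]$;
- $g$ is nonincreasing on $[1,2]$, with $|g'|\le1$ there;
- $g=L^{1-t_m}c_{m'}$ on $\widehat W_m$;
- $g$ has at most three weakly monotone pieces on $[-1,3]$.

This is possible because the plateau values decrease exponentially, while the gaps between plateaus decrease polynomially. The circle map $g$ has entropy at most $\log3$ [15].

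Let $\xi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Fix $A$ with $Ar\min\{1,p\}>1$, and put $N_m:=L^{lm/r}m^{-A}$. For $x\in[-4,4]^d$, define
$$u_{m,i}(x):=L^{1-t_m}w_{m'}\sin(N_mx_i)\,\xi\Big(\frac{x_i-c_m}{w_m}\Big)\prod_{k\ne i}\xi(N_mx_k).$$
The $i$th component of $f$ is $g(x_i)+\sum_mu_{m,i}(x)$ for $i\le l$, and $g(x_i)$ for $i>l$.

The derivatives of $u_{m,i}$ of order $n$ are $O(L^{-lm}N_m^n)$, and its support lies in a box with $d-1$ sides of length $4/N_m$. Its Besov quasi-norm is therefore at most
$$CL^{-lm}N_m^{s-(d-1)/p}=Cm^{-Ar}.$$
By the choice of $A$, the map $f$ is of class $B^s_{p,\infty}$. Since $r>1$, the perturbation is small in $C^1$ when $m_0$ is large. It affects the $i$th row of $Df$ only where $|g'(x_i)|\le1$. So the absolute row sums of $Df$ are at most $L$. As $Df(0)=L\cdot\mathrm{Id}$, we get $R(f)=\log L$.

If $x_i\in\widehat W_m$, the $i$th coordinate moves to $L^{1-t_m}W_{m'}$, whatever the other coordinates are. It is then multiplied by $L$ until it reaches $W_{m'}$, after $t_m$ steps in all.

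Suppose in addition that $i\le l$, that $x_i\in W_m$, and that
$$|x_k|\le2L^{-m}\quad\text{for all }k\ne i.\tag{6.1}$$
Since $r\ge l$, all the cutoff factors equal one. The passage from $W_m$ to $W_{m'}$ is then given by
$$\Phi_m(x):=c_{m'}+w_{m'}\sin(N_mx).$$
This map has $n_m\ge cw_mN_m$ branches onto $W_{m'}$, and $m^{-1}\log n_m\to(l/r)\log L$.

*Proof of (i).* Consider the box
$$K_m:=W_m\times L^{-m}W_m\times\dots\times L^{-(d-1)m}W_m.$$
Its coordinates visit $W_m$ in turn, at intervals of $m$ steps, and (6.1) holds at every visit. Thus $f^{dm}$ maps $K_m$ to itself, and is conjugate there to $\Phi_m\times\dots\times\Phi_m$. It follows that $h_{\rm top}(f,K_m)\ge m^{-1}\log n_m$. All forward images of $K_m$ have diameter $O(w_m)$. Letting $m\to\infty$ gives $h^*(f)\ge dR(f)/r$, and Theorem 5.1 gives equality.

*Proof of (ii).* Put $\tau_m:=\sum_{m_0\le n<m}n$, so that $t_m=\tau_{m+l}-\tau_m$. Let $\sigma$ be an affine parametrization of
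$$\prod_{i=0}^{l-1}L^{-\tau_{m_0+i}}W_{m_0+i}\times\{0\}^{d-l}.$$
At time $\tau_m$, the first $l$ coordinates lie, in cyclic order, in the intervals $L^{\tau_m-\tau_{m+i}}W_{m+i}$ for $0\le i<l$. In particular, (6.1) holds at each visit.

The map $f^{\tau_m}\circ\sigma$ is thus a product of interval maps. It covers the product of these intervals at least $\prod_{m_0\le k<m}n_k$ times, and that box has volume at least $e^{-Cm}$. Since $\tau_m\sim m^2/2$, we obtain $v_l(f)\ge(l/r)\log L$.

Finally, an orbit enters each set $\{x_i\in\widehat W_m\}$ at most once. These sets are therefore null for every invariant probability measure, and $f$ agrees almost everywhere with $g\times\dots\times g$. The variational principle gives $h_{\rm top}(f)\le d\log3$. ∎

**Remark 6.2.** Theorem 5.1 has no counterpart for $s<1+d/p$, even if $f$ is assumed to be $C^1$. Take $g$ as above with $m'=m$ and $t_m=m$. For each $i\le d$, use the perturbations
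$$L^{1-m}\omega_m\sin\Big(\frac{L^m(x_i-c_m)}{m\,\omega_m}\Big)\prod_{k=1}^d\xi\Big(\frac{x_k-c_m}{\omega_m}\Big),\qquad0<\omega_m\le w_m.$$
For distinct $m$ their supports are disjoint, and their $C^1$ norms are $O(1/m)$. Their Besov quasi-norms are at most $C_m\omega_m^{1+d/p-s}$, which can be made arbitrarily small. The cube with center $(c_m,\dots,c_m)$ and radius $\omega_m$ returns to itself after $m$ steps, with at least $(cL^m/m)^d$ full branches. Hence $h^*(f)=dR(f)$, the largest value possible for a $C^1$ map.

**Remark 6.3.** For $p\ge1$, the same derivative estimates place the examples of Theorem 6.1 in $W^{s,p}$, so the exponent is also optimal for Sobolev classes. The condition $r\ge l$ always holds for curves. Theorem 5.1 remains valid when $r<l$ (or $r<d$ for tail entropy), but we do not know the best coefficient in that range. The borderline case $s=1+d/p$ is also left open.

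## References

[1] M. Sh. Birman and M. Z. Solomyak. Piecewise polynomial approximations of functions of the classes $W_p^\alpha$. *Mat. Sb.* **73** (1967).

[2] J. Bochnak, M. Coste and M.-F. Roy. *Real Algebraic Geometry*. Springer, 1998.

[3] L. Buhovsky, J. Payette, I. Polterovich, L. Polterovich, E. Shelukhin and V. Stojisavljević. Coarse nodal count and topological persistence. arXiv:2206.06347.

[4] D. Burguet. A proof of Yomdin–Gromov's algebraic lemma. *Israel J. Math.* **168** (2008).

[5] J. Buzzi. Intrinsic ergodicity of smooth interval maps. *Israel J. Math.* **100** (1997).

[6] B. Chazelle, H. Edelsbrunner, L. Guibas and M. Sharir. A singly exponential stratification scheme for real semi-algebraic varieties and its applications. *Theoret. Comput. Sci.* **84** (1991).

[7] B. Chazelle and J. Friedman. A deterministic view of random sampling and its use in geometry. *Combinatorica* **10** (1990).

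[8] R. DeVore. Nonlinear approximation. *Acta Numer.* **7** (1998).

[9] M. Gromov. Entropy, homology and semialgebraic geometry. *Astérisque* **145–146** (1987).

[10] L. Guth. Polynomial partitioning for a set of varieties. *Math. Proc. Cambridge Philos. Soc.* **159** (2015).

[11] G. Liao, M. Viana and J. Yang. The entropy conjecture for diffeomorphisms away from tangencies. *J. Eur. Math. Soc.* **15** (2013).

[12] C. Luo and D. Yang. Symbolic extension of $C^{1,\alpha}$ maps in arbitrary dimensions. arXiv:2608.05701.

[13] M. Misiurewicz. Diffeomorphism without any measure with maximal entropy. *Bull. Acad. Polon. Sci.* **21** (1973).

[14] M. Misiurewicz. Topological conditional entropy. *Studia Math.* **55** (1976).

[15] M. Misiurewicz and W. Szlenk. Entropy of piecewise monotone mappings. *Studia Math.* **67** (1980).

[16] S. Newhouse. Continuity properties of entropy. *Ann. of Math.* **129** (1989).

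[17] OpenAI. A $C^1$ counterexample to the entropy conjecture. Preprint, github.com/openai/math, September 2026.

[18] J. Pila and A. J. Wilkie. The rational points of a definable set. *Duke Math. J.* **133** (2006).

[19] M. Shub. Dynamical systems, filtrations and entropy. *Bull. Amer. Math. Soc.* **80** (1974).

[20] D. Tang and Z. Li. The Downarowicz–Newhouse bound for symbolic extension entropy. arXiv:2612.32212.

[21] H. Triebel. *Theory of Function Spaces III*. Birkhäuser, 2006.

[22] Y. Yomdin. Volume growth and entropy. *Israel J. Math.* **57** (1987).

[23] Y. Yomdin. Semialgebraic complexity of functions. *J. Complexity* **21** (2005).

[24] Y. Yomdin. Smooth parametrizations in dynamics, analysis, diophantine and computational geometry. arXiv:1406.1719.
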